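\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale={0.72,0.74}]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}

\title{Journ\'e's Lemma without Product Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Journ\'e's Lemma says that a function which is regular along two transverse
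continuous foliations is regular. We prove this, with no loss in the H\"older
exponent, for any number of foliations whose tangent spaces span.
When they do not span, we show that smoothness along the leaves still implies
smoothness if the tangent bundles are $\theta$-H\"older, points at distance
$h$ are joined by leafwise paths of length $O(h^{1/\kappa})$, and
$\kappa(1-\theta)<1$. The conclusion can fail when $\kappa(1-\theta)=1$.
Neither absolute continuity nor joint integrability is assumed.
As an application, we obtain open sets of partially hyperbolic diffeomorphisms
of $\T^3$ for which every continuous solution of a smooth cohomological
equation is smooth. The proofs are based on the idea, taken from Caravenna and
Zambotti, of measuring regularity with a single test function.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that a region of $\R^d$ is filled by several families of smooth curves,
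and that a function $u$ is smooth along each curve, with uniform bounds.
Is $u$ smooth?

For the lines parallel to the coordinate axes, the answer is classically yes.
The foliations met in hyperbolic dynamics are less docile: each leaf is smooth,
but the leaves vary only continuously, so that they cannot be straightened by a
smooth change of variables. Journ\'e \cite{Jou88} proved that the answer is
still yes for \emph{two transverse} foliations, and his lemma has become a
basic tool in rigidity theory. The proof interpolates $u$ by polynomials on the
grid formed by the leaves. Such a grid is usually missing for three foliations
of $\R^3$, or for two foliations by curves of $\R^3$. Two problems arise.
\begin{enumerate}
\item Does Journ\'e's Lemma hold for three or more foliations whose tangent
spaces span $\R^d$?
\item Does it hold when the tangent spaces do not span, but all points can be
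reached by moving along leaves? In other words, is there a theorem of
H\"ormander type for rough foliations?
\end{enumerate}

We give a positive answer to the first problem in Theorem~\ref{th:span}.
For the second one the answer is negative in general, and it is positive under
a \emph{sharp} relation between the roughness of the foliations and the length
of the connecting paths, see Theorem~\ref{th:acc}. We then apply this result to
the cohomological equation over partially hyperbolic diffeomorphisms, see
Theorem~\ref{th:dyn}.

Our starting point is the proof of Hairer's Reconstruction Theorem by Caravenna
and Zambotti \cite{CZ20}. They show that the H\"older regularity of a
distribution is decided by the translates and dilates of \emph{one arbitrary
test function} with non-zero integral. The problem is thus reduced to bounding
one scalar quantity at each scale, and we are free to choose a test function
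which suits the foliations. For the first problem we build it from
one-dimensional averages. For the second one we carry it along the leaves,
and we tweak it on the way so that it keeps reproducing polynomials.

\subsection*{A look at the literature}

Regularity along rough foliations was first studied by de la Llave, Marco and
Moriy\'on \cite{LMM86} through elliptic theory, and by Hurder and Katok
\cite{HK90} through Fourier analysis. Rauch and Taylor \cite{RT05} and Fisher,
Kalinin and Spatzier \cite{FKS13} treat several foliations by microlocal
methods. These approaches need the tangent spaces to span and the foliations to
be absolutely continuous, with Jacobians that are regular along the leaves.
Journ\'e's argument needs no absolute continuity. It was extended to Cantor
sets \cite{Lla92} and to general moduli of continuity \cite{Nit08}, but it
applies to more than two foliations only by iteration, when they are jointly
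integrable. To our knowledge, the first problem was open without assumptions of
one of these two kinds.

The second problem was solved by Katok and Spatzier \cite{KS94} for
\emph{smooth} bracket-generating distributions, by subelliptic estimates.
Katok and Kononenko \cite{KK96} introduced a H\"older form of accessibility in
order to study the cohomological equation over partially hyperbolic systems.
The most general regularity result for this equation that we know is due to
Wilkinson \cite[Theorem~A]{Wil13}: for an accessible and strongly $r$-bunched
smooth system, continuous solutions are of class $C^r$. This gives smooth
solutions only under bunching of every order, which fails as soon as one
periodic orbit has a non-zero center exponent.

Besides \cite{CZ20}, we borrow three ideas. The absorption argument of
Section~\ref{sec:span} is the usual freezing of coefficients, as in
\cite{Caf89}. Polynomial interpolation at nodes which lie on nearby leaves goes
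back to \cite{Jou88}. In Section~\ref{sec:dyn}, non-integrability is deduced
from the roughness of the invariant bundles along unstable leaves, an idea that
comes from Tsujii and Zhang \cite{TZ23}, see also \cite{EPZ23}.

\subsection*{Outline of the paper}

Section~\ref{sec:notation} fixes the notation and Section~\ref{sec:fol}
defines foliations and accessibility. The two regularity theorems are stated in
Section~\ref{sec:main}, and Section~\ref{sec:nec} shows that the threshold in
the second one is necessary. Their proofs occupy
Sections~\ref{sec:single}--\ref{sec:acc}. Section~\ref{sec:dyn} contains the
application to dynamics.

\section{Notation}\label{sec:notation}

We write $\|\cdot\|$ for the supremum norm and $e_1,\dots,e_d$ for the standard
basis of $\R^d$. If $B$ is a ball, $aB$ is the concentric ball with $a$ times
its radius. For a non-integer $\beta>0$ with integer part $k$, the space
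$C^\beta$ consists of the functions of class $C^k$ whose derivatives of order
$k$ are $(\beta-k)$-H\"older. A family of functions is \emph{bounded in
$C^\infty$} if it is bounded in $C^N$ for every $N$.

A \emph{test function} is a smooth function with compact support. For a test
function $\varphi$ on $\R^d$ and $h>0$ we set
\[
 \varphi_h(x):=h^{-d}\varphi(x/h).
\]

\section{Foliations and accessibility}\label{sec:fol}

Our results are local, so we work in an open set $\Omega\subseteq\R^d$.

\begin{definition}[Foliations]\label{def:fol}
Let $\beta>1$ be a non-integer, or $\beta=\infty$. A \emph{foliation with
$C^\beta$ leaves} is a partition $\cF$ of $\Omega$ into immersed manifolds of
some dimension $n$, with the following property. In suitable linear coordinates
$\R^n\times\R^{d-n}$, a neighborhood of any point is the image of a product of
open balls under a homeomorphism
\[
 (z,b)\mapsto(z,g(z,b))
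\]
such that the graphs of the maps $g(\cdot,b)$ are open subsets of leaves, these
maps are bounded in $C^\beta$ uniformly in $b$, and $\partial_z g$ is
continuous in $(z,b)$.

A function $u:\Omega\to\R$ is \emph{$C^\beta$ along $\cF$} if these
neighborhoods can be chosen so that the functions $z\mapsto u(z,g(z,b))$ are
bounded in $C^\beta$ uniformly in $b$.
\end{definition}

A \emph{leg} for the foliations $\cF_1,\dots,\cF_m$ is a $C^1$ curve contained
in a leaf of one of them. A \emph{path} is a finite concatenation of legs.

\begin{definition}[Accessibility]\label{def:acc}
Let $\kappa\ge1$. The foliations $\cF_1,\dots,\cF_m$ are
\emph{$\kappa$-accessible} if every point of $\Omega$ has a neighborhood $U$
and constants $C,L$ such that, for all $x,y\in U$, there is a path with at most
$L$ legs, each of length at most $C|x-y|^{1/\kappa}$, which starts at $x$ and
ends within distance $\frac12|x-y|$ of $y$.
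\end{definition}

By iteration, $\frac12$ can be replaced by any number in $(0,1)$, so the
definition makes sense on manifolds. It is implied by the local H\"older
transitivity of \cite{KK96}, in which the path has to end exactly at $y$.

\begin{example}
If the tangent spaces span $\R^d$ at every point, the foliations are
$1$-accessible, see Step~1 in Section~\ref{sec:span}. If they are smooth, and
brackets of length at most $s$ of tangent vector fields span $\R^d$, they are
$s$-accessible \cite{NSW85}.
\end{example}

\subsection*{Curves}

We only use the foliations through finitely many families of curves. In the
coordinates of Definition~\ref{def:fol}, for $x=(z,g(z,b))$ and $1\le i\le n$,
consider the curve $t\mapsto(z+te_i,g(z+te_i,b))$. Doing this for each
foliation, we obtain maps $\gamma_j(t,x)$, defined for $|t|\le t_0$ and $x$
near a given point. They are continuous in $(t,x)$ and satisfy
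\begin{equation}\label{eq:curves}
 \gamma_j(0,x)=x,\qquad \partial_t\gamma_j(t,x)=X_j(\gamma_j(t,x)),
\end{equation}
where the $X_j$ are continuous vector fields which span the tangent spaces of
the leaves. They are $\theta$-H\"older if the tangent bundles are. A short leg
can be replaced by at most $d$ arcs of these curves, of no more than comparable
length. If $u$ is $C^\beta$ along all the foliations, then
\begin{equation}\label{eq:along}
 \gamma_j(\cdot,x)\ \text{ and }\ u(\gamma_j(\cdot,x))
 \quad\text{are bounded in $C^\beta$, uniformly in $x$.}
\end{equation}

\begin{remark}[Cutoffs]\label{rem:cutoff}
Property \eqref{eq:along} persists if $u$ is multiplied by a test function.
To prove regularity near a point, we may therefore assume that $u$ is defined
on $\R^d$ and supported in a small ball $B$, and that the curves are defined
for $x\in4B$.
\end{remark}

\section{The Regularity Theorems}\label{sec:main}

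For $m=2$ and complementary tangent spaces, our first result is Journ\'e's
Lemma.

\begin{theorem}[Spanning foliations]\label{th:span}
Let $\beta>1$ be a non-integer, or $\beta=\infty$. Let $\cF_1,\dots,\cF_m$ be
foliations of $\Omega$ with $C^\beta$ leaves, such that
\[
 T_x\cF_1+\dots+T_x\cF_m=\R^d\qquad\text{for all }x\in\Omega.
\]
If $u$ is $C^\beta$ along each $\cF_i$, then $u$ is locally of class $C^\beta$.
\end{theorem}

The second result does not require the tangent spaces to span.

\begin{theorem}[Accessible foliations]\label{th:acc}
Let $\cF_1,\dots,\cF_m$ be $\kappa$-accessible foliations of $\Omega$ with
$C^\infty$ leaves, whose tangent bundles are locally $\theta$-H\"older for some
$\theta\in(0,1]$. Assume that
\begin{equation}\label{eq:threshold}
 \kappa\,(1-\theta)<1 .
\end{equation}
If $u$ is continuous, and $C^\infty$ along each $\cF_i$, then
$u\in C^\infty(\Omega)$.
\end{theorem}

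\begin{remark}
Condition \eqref{eq:threshold} holds for every $\theta>0$ when $\kappa=1$,
which is the setting of Journ\'e. It holds for every $\kappa$ when $\theta=1$,
which includes the smooth setting of Katok and Spatzier. For $\kappa=2$, the
exponent of contact geometry, it asks for $\theta>\frac12$.
\end{remark}

\subsection{Guide to the proofs}

Both theorems are proved by estimating $u-u*\varphi_h$ for one test function
$\varphi$.
\begin{itemize}
\item Section~\ref{sec:single} explains why this is enough.
\item Section~\ref{sec:basic} shows that curves which start at distance $h$
stay almost parallel for a time of order $h^{1-\theta}$. Condition
\eqref{eq:threshold} says that this is much longer than the time
$h^{1/\kappa}$ needed to explore a ball of radius $h$.
\item Sections~\ref{sec:span} and~\ref{sec:acc} contain the proofs of
Theorems~\ref{th:span} and~\ref{th:acc}.
\end{itemize}

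\section{Necessity of the threshold}\label{sec:nec}

The strict inequality in \eqref{eq:threshold} cannot be relaxed. In particular,
accessibility alone does not imply regularity.

\begin{proposition}
Let $q\ge3$ be an odd integer. There are two $q$-accessible foliations of
$\R^2$ with $C^\infty$ leaves and $(1-\frac1q)$-H\"older tangent bundles, and a
continuous function which is $C^\infty$ along both but is not differentiable.
\end{proposition}

\begin{proof}
In coordinates $(x,z)$, let $\cF_\pm$ consist of the curves $z=(c\pm x)^q$,
$c\in\R$. Their tangent fields $(1,\pm q|z|^{1-1/q})$ are
$(1-\frac1q)$-H\"older. The function $u=z^{1/q}$ equals $c\pm x$ on a leaf, so
it is $C^\infty$ along both foliations. In the coordinates $(x,u)$ the leaves
are the lines of slope $\pm1$. Two points at distance $h\le1$ have
$u$-coordinates at distance $O(h^{1/q})$. Locally, they are thus joined by two
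legs of length $O(h^{1/q})$.
\end{proof}

\section{A single test function}\label{sec:single}

We begin by tweaking a test function, as in \cite[Lemma~8.1]{CZ20}. Fix an
integer $k\ge0$ and an even test function $\phi^0$ on $\R$, supported in
$[-\frac1d,\frac1d]$, with integral one. The Vandermonde system
\[
 \sum_{i=0}^k c_i=1,\qquad \sum_{i=0}^k c_i\,2^{-ij}=0\quad(1\le j\le k)
\]
has a solution, and we set
\begin{equation}\label{eq:tweak}
 \phi:=\sum_{i=0}^k c_i\,\phi^0_{2^{-i}},\qquad
 \varphi(x):=\phi(x_1)\cdots\phi(x_d).
\end{equation}
Then $\varphi$ is even and supported in the closed unit ball. Both $\phi$ and
$\varphi$ \emph{reproduce polynomials} of degree at most $k$: for instance,
$\int Q\varphi=Q(0)$ for every such polynomial $Q$.

The next lemma is a version of \cite[Theorem~12.4]{CZ20} for positive
exponents, and it rests on the same identity \eqref{eq:key}. It holds for any
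test function with integral one.

\begin{lemma}[One test function is enough]\label{lem:single}
Let $\varphi$ be a test function with $\int\varphi=1$, and let
$\rho:=\varphi_2*\varphi$. Let $\beta>0$ be a non-integer with integer part
$k$. For a continuous function $u$ with compact support, set
$E(h):=\|u-u*\varphi_h\|$.
\begin{enumerate}
\item If $E(h)=O(h^\beta)$ as $h\downarrow0$, then $u\in C^\beta$.
\item If $\|u\|\le1$ and $E(h)\le\Theta h^\beta$ for all $h\ge R$, then
$v:=u*\rho_R$ satisfies
\begin{gather*}
 \|u-v\|\le C\Theta R^\beta,\qquad
 \|\nabla^{k+1}v\|\le C\Theta R^{\beta-k-1},\\
 \|\nabla^jv\|\le C\Theta^{j/\beta}\quad(1\le j\le k),
\end{gather*}
where $C$ depends only on $\varphi$ and $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\rho_h=\varphi_{2h}*\varphi_h$, we have
\begin{equation}\label{eq:key}
 \rho_{h/2}-\rho_h=\varphi_h*(\varphi_{h/2}-\varphi_{2h}).
\end{equation}
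Let $u^{(h)}:=u*(\rho_{h/2}-\rho_h)$. If we put the derivatives on the first
factor in \eqref{eq:key}, we get
\begin{equation}\label{eq:block}
 \|\nabla^ju^{(h)}\|\le C_j\,h^{-j}\big(E(h/2)+E(2h)\big),\qquad j\ge0.
\end{equation}

For (1), write $u=u*\rho+\sum_{i\ge0}u^{(2^{-i})}$. By \eqref{eq:block} the
series converges in $C^k$. For $|x-y|\le1$, the increment of its derivatives of
order $k$ between $x$ and $y$ is at most
\[
 C\sum_{i\ge0}\min\big\{2^{i(k+1-\beta)}|x-y|,\ 2^{i(k-\beta)}\big\}
 \le C|x-y|^{\beta-k}.
\]

For (2), we have $\|u-v\|\le E(R)+\|\varphi\|_{L^1}E(2R)$. Moreover
$v=\sum_{i\ge1}u^{(h_i)}$ with $h_i=2^iR$, and $E\le C$ because $\|u\|\le1$.
Hence
\[
 \|\nabla^jv\|\le C\sum_{i\ge1}h_i^{-j}\min\{\Theta h_i^\beta,1\}.
\]
For $j=k+1$ the sum is at most $C\Theta R^{\beta-k-1}$. For $1\le j\le k$ we
split it at $h_i=\Theta^{-1/\beta}$ and obtain $C\Theta^{j/\beta}$.
\end{proof}

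\section{Basic estimates on curves}\label{sec:basic}

We use the Landau--Kolmogorov inequality in the following form. If
$f\in C^N([-r,r])$ satisfies $\|f\|\le a$ and $r^N\|f^{(N)}\|\le b$ with
$a\le b$, then
\begin{equation}\label{eq:LK}
 r^i\|f^{(i)}\|\le C_N\,a^{1-i/N}\,b^{i/N},\qquad 0\le i\le N.
\end{equation}

\begin{lemma}[Nearby curves]\label{lem:near}
Let $X$ be a $\theta$-H\"older vector field, with $0<\theta<1$. Consider a
family of integral curves of $X$, defined on $[-t_0,t_0]$ and bounded in
$C^\infty$. Let $D=\tilde\gamma-\gamma$ be the difference of two of them, with
$|D(0)|\le h$. If $c>0$ is small enough, then for small $h$ and
$|t|\le r:=c\,h^{1-\theta}$ we have
\begin{equation}\label{eq:near}
 |D(t)-D(0)|\le C|t|\,h^\theta\le Cc\,h,\qquad
 |D^{(i)}(t)|\le C_i\,h\,r^{-i}\quad(i\ge0).
\end{equation}
Here $C$ depends only on the H\"older constant of $X$, while $C_i$ may also
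depend on $\theta$, on $c$ and on the bounds for the family.
\end{lemma}

\begin{proof}
As long as $|D|\le2h$, we have $|D'|\le Ch^\theta$. For $c$ small this keeps
$|D|\le2h$ on $[-r,r]$, and the first estimate follows. For
$N\ge1/(1-\theta)$ we have $r^N\|D^{(N)}\|\le C_Nh$, so \eqref{eq:LK} gives the
second one.
\end{proof}

\section{Proof of the Regularity Theorem for spanning foliations}
\label{sec:span}

We prove Theorem~\ref{th:span}. It is enough to treat finite $\beta$. Let
$k\ge1$ be its integer part, and let $\phi,\varphi$ be given by
\eqref{eq:tweak}.

\subsubsection*{Step 0. Setup}

Fix $x_0\in\Omega$. Among the families of curves in \eqref{eq:curves}, select
$\gamma_1,\dots,\gamma_d$ whose velocities at $x_0$ form a basis. After a
linear change of variables, $X_j(x_0)=e_j$. Let $K\ge1$ and
$\epsilon\in(0,\frac1{2d})$ be two numbers, to be chosen in Step~4 in terms of
$d$ and $\beta$ only. By continuity of the $X_j$, we can take $t_0$ and a ball
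$B$ centered at $x_0$ so small that
\begin{equation}\label{eq:cone}
 |\gamma_j(t,x)-x-te_j|\le\epsilon|t|\qquad\text{for }x\in4B,\ |t|\le t_0.
\end{equation}
By Remark~\ref{rem:cutoff}, we may assume that $u$ is supported in $B$ and that
$\|u\|\le1$.

In this section, $C$ denotes constants which depend only on $d$ and $\beta$.
Constants denoted by $M$ may depend on all the data, but not on the scale $h$.

\subsubsection*{Step 1. Joining nearby points}

Let $x\in3B$ and let $y$ be close to $x$. For small $\mathbf t\in\R^d$, let
$\Gamma(\mathbf t)$ be the point reached from $x$ by following
$\gamma_1,\dots,\gamma_d$ in turn, for times $t_1,\dots,t_d$. The map $\Gamma$
is continuous, and $|\Gamma(\mathbf t)-x-\mathbf t|\le\frac12|\mathbf t|$ by
\eqref{eq:cone}. Hence $\mathbf t\mapsto\mathbf t-\Gamma(\mathbf t)+y$ sends
the closed ball of radius $2|x-y|$ centered at $0$ into itself. By Brouwer's
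theorem it has a fixed point, so
\begin{equation}\label{eq:join}
 y=\Gamma(\mathbf t)\qquad\text{for some }|\mathbf t|\le2|x-y|.
\end{equation}
Together with \eqref{eq:along}, this shows that $u$ is continuous.

\subsubsection*{Step 2. Decomposition}

With $E$ as in Lemma~\ref{lem:single}, define
\[
 \Theta(h):=\max\Big\{1,\ \sup_{h'\ge h}\,(h')^{-\beta}E(h')\Big\}.
\]
This is finite for every $h>0$, since $u$ is bounded. By
Lemma~\ref{lem:single}(1), our goal is to show that $\Theta$ stays bounded as
$h\downarrow0$.

Fix a small $h$ and write $\Theta=\Theta(h)$. We decompose $u=v+w$ with
$v:=u*\rho_{Kh}$. Lemma~\ref{lem:single}(2) gives
\begin{equation}\label{eq:vw}
\begin{gathered}
 \|w\|\le C\Theta K^\beta h^\beta,\qquad
 h^{k+1}\|\nabla^{k+1}v\|\le C\Theta K^{\beta-k-1}h^\beta,\\
 \|\nabla^jv\|\le C\Theta^{k/\beta}\quad(1\le j\le k).
\end{gathered}
\end{equation}
For small $h$, all the functions considered below vanish outside $2B$.

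Let $x\in4B$, let $\gamma=\gamma_j(\cdot,x)$, and let $P$ be the Taylor
polynomial of $v$ of order $k$ at $x$. For $|t|\le h$ we have
$|\gamma(t)-x|\le2h$, so that
\[
 |v(\gamma(t))-P(\gamma(t))|\le C\Theta K^{\beta-k-1}h^\beta.
\]
By \eqref{eq:along} and \eqref{eq:vw}, the $C^\beta$ norm of
$(u-P)\circ\gamma$ is at most $M\Theta^{k/\beta}$. Taylor's formula in $t$ then
provides a polynomial $Q$ of degree at most $k$ such that
\begin{equation}\label{eq:eta}
 \sup_{|t|\le h}|w(\gamma(t))-Q(t)|\le
 \eta:=\big(C\Theta K^{\beta-k-1}+M\Theta^{k/\beta}\big)h^\beta .
\end{equation}

\subsubsection*{Step 3. From curves to lines}

The polynomial in \eqref{eq:eta} is bounded by $\|w\|+\eta$ on $[-h,h]$, so its
derivative is bounded there by $C(\|w\|+\eta)/h$. It follows that
\[
 |w(\gamma_j(t,x))-w(x)|\le C(\eta+\epsilon\|w\|)
 \qquad\text{for }|t|\le2\epsilon h.
\]
By \eqref{eq:join}, the same bound holds for $|w(x)-w(y)|$ whenever
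$|x-y|\le\epsilon h$. In view of \eqref{eq:cone}, we can now replace
$\gamma(t)$ by $x+te_j$ in \eqref{eq:eta}, at the price of replacing $\eta$ by
$C(\eta+\epsilon\|w\|)$. Since $\phi$ reproduces $Q$, the operators
\[
 A_jw(x):=\int_\R w(x+te_j)\,\phi_h(t)\dd t
\]
satisfy $\|w-A_jw\|\le C(\eta+\epsilon\|w\|)$. Their norms are at most
$\|\phi\|_{L^1}$, and $A_1\cdots A_dw=w*\varphi_h$. Therefore
\begin{equation}\label{eq:wbound}
 \|w-w*\varphi_h\|\le C(\eta+\epsilon\|w\|).
\end{equation}

\subsubsection*{Step 4. Conclusion}

As $\varphi$ reproduces polynomials of degree at most $k$, we also have
$\|v-v*\varphi_h\|\le Ch^{k+1}\|\nabla^{k+1}v\|$. With \eqref{eq:vw} and
\eqref{eq:wbound}, this yields
\[
 h^{-\beta}E(h)\le C\big(K^{\beta-k-1}+\epsilon K^\beta\big)\Theta(h)
 +M\,\Theta(h)^{k/\beta}
\]
for all $h$ below some $h_0>0$. We choose first $K$ and then $\epsilon$ so that
the coefficient of $\Theta(h)$ is at most $\frac12$. Since $\Theta$ is
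non-increasing, taking the supremum over the scales in $[h,h_0]$ gives
\[
 \Theta(h)\le\Theta(h_0)+\tfrac12\Theta(h)+M\,\Theta(h)^{k/\beta}.
\]
Because $k<\beta$, this bounds $\Theta(h)$ independently of $h$. \qed

\section{Proof of the Regularity Theorem for accessible foliations}
\label{sec:acc}

We prove Theorem~\ref{th:acc}. In this section constants may depend on all the
data, but not on the scale $h$ or on the base point.

\subsubsection*{Step 0. Setup}

By Remark~\ref{rem:cutoff} we may assume that $u$ is supported in a small ball
$B$. We may also assume that $\theta<1$, since \eqref{eq:threshold} is an open
condition. Set
\[
 \epsilon_0:=\frac1\kappa-(1-\theta)>0,\qquad \beta_0:=\frac1{2\kappa},
 \qquad\epsilon:=\frac{\epsilon_0\beta_0}2 .
\]

Let $x\in2B$ and $|x-y|\le h$, with $h$ small. Applying
Definition~\ref{def:acc} repeatedly, we find consecutive paths, the first of
which starts at $x$, whose endpoints converge to $y$. The $i$-th path consists
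of a bounded number of arcs of the curves $\gamma_j$, run for times at most
$C(2^{-i}h)^{1/\kappa}$. Summing over the arcs, we obtain for every continuous
function $G$ and every $a>0$ the implication
\begin{equation}\label{eq:chain}
\begin{gathered}
 |G(\gamma_j(t,x'))-G(x')|\le a|t|^{\beta_0}
 \quad\text{for all }j,\ x'\in3B,\ |t|\le Ch^{1/\kappa}\\
 \Longrightarrow\qquad |G(x)-G(y)|\le C'a\,h^{\beta_0/\kappa}.
\end{gathered}
\end{equation}
The same summation, applied to $u$, which is Lipschitz along the curves, shows
that $u$ is $\frac1\kappa$-H\"older.

\subsubsection*{Step 1. Strategy}

Assume that $u\in C^\beta$ for a non-integer $\beta\ge\beta_0$. We will show
that $u\in C^{\beta'}$ for every positive non-integer
$\beta'\le\beta+\epsilon$. Since $\epsilon$ does not depend on $\beta$, this
proves the theorem.

Let $k$ be the integer part of $\beta$, and let $\varphi$ be given by
\eqref{eq:tweak}. For small $h$ we consider
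\[
 G(x):=u(x)-\int u(x+hy)\,\varphi(y)\dd y=(u-u*\varphi_h)(x).
\]
We know that $G=O(h^\beta)$. We are going to prove that $G$ is almost constant
along the curves, namely
\begin{equation}\label{eq:goal}
 |G(\gamma_j(t,x))-G(x)|\le C\,h^{\beta-\epsilon}\,(|t|/r)^{\beta_0}
 \qquad\text{for }|t|\le r:=c\,h^{1-\theta},
\end{equation}
where $c>0$ is a small constant. We cannot simply differentiate $G$ along a
curve, because the translates of a curve need not lie in leaves. We compare $G$
instead with a quantity which only involves the values of $u$ on true curves.

\subsubsection*{Step 2. Transport of the test function}

Fix $j$ and $x\in3B$, and write $\gamma=\gamma_j$. For $|y|\le1$ and
$|t|\le r$, set
\[
 x_t:=\gamma(t,x),\qquad Y_t(y):=\frac{\gamma(t,x+hy)-x_t}{h}.
\]
The map $Y_t$ is merely continuous in $y$, but it is smooth in $t$. By
Lemma~\ref{lem:near},
\begin{equation}\label{eq:Y}
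 |Y_t(y)-y|\le Cc\,|t|/r,\qquad|\partial_t^iY_t(y)|\le C_i\,r^{-i}.
\end{equation}

We now tweak $\varphi$ so that it reproduces polynomials after transport.
The monomials are linearly independent on the unit ball. Hence there are test
functions $\psi_\alpha$ supported in this ball, indexed by the multi-indices
with $|\alpha|\le k$, such that
$\int y^{\alpha'}\psi_\alpha=\delta_{\alpha\alpha'}$. We can take
$\psi_0=\varphi$. Consider the matrix
\[
 \mathsf M_{\alpha'\alpha}(t):=\int Y_t(y)^{\alpha'}\psi_\alpha(y)\dd y .
\]
By \eqref{eq:Y} it differs from the identity by at most $Cc\,|t|/r$. We fix $c$
so small that this is at most $\frac12$ in operator norm, and that
$|Y_t|\le2$. Define
\[
 \varphi^t:=\sum_{|\alpha|\le k}\big(\mathsf M(t)^{-1}\big)_{\alpha0}\,
 \psi_\alpha .
\]
By construction,
\begin{equation}\label{eq:reprod}
 \int Q(Y_t(y))\,\varphi^t(y)\dd y=Q(0)
 \qquad\text{for all polynomials $Q$ of degree at most $k$,}
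\end{equation}
and \eqref{eq:Y} implies
\begin{equation}\label{eq:phit}
 \|\varphi^t-\varphi\|\le C|t|/r,\qquad
 \|\partial_t^i\varphi^t\|\le C_i\,r^{-i}.
\end{equation}
Our substitute for $G(x_t)$ is
\begin{equation}\label{eq:H}
 H(t):=u(\gamma(t,x))-\int u(\gamma(t,x+hy))\,\varphi^t(y)\dd y .
\end{equation}
Note that $H(0)=G(x)$.

\subsubsection*{Step 3. Proof of \eqref{eq:goal}}

Fix $t$. Let $P$ be the Taylor polynomial of $u$ of order $k$ at $x_t$, and set
$U(y):=(u-P)(x_t+hy)$. Since $u\in C^\beta$ and $\beta_0\le\min\{1,\beta\}$,
\[
 |U(y)|\le Ch^\beta,\qquad|U(y)-U(y')|\le Ch^\beta|y-y'|^{\beta_0}
 \qquad\text{for }|y|,|y'|\le2.
\]
By \eqref{eq:reprod}, the polynomial $P$ contributes neither to $H(t)$ nor to
$G(x_t)$. Thus
\[
 H(t)=-\int U(Y_t(y))\,\varphi^t(y)\dd y,\qquad
 G(x_t)=-\int U(y)\,\varphi(y)\dd y .
\]
From \eqref{eq:Y} and \eqref{eq:phit} we deduce that, for $|t|\le r$,
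\begin{equation}\label{eq:HG}
 |H(t)|\le Ch^\beta,\qquad|H(t)-G(x_t)|\le Ch^\beta(|t|/r)^{\beta_0}.
\end{equation}

On the other hand, each factor in \eqref{eq:H} is smooth in $t$. By
\eqref{eq:along} and \eqref{eq:phit}, we have $r^N\|H^{(N)}\|\le C_N$ for
\emph{every} $N$. We interpolate between this bound and the first one in
\eqref{eq:HG}. For $N\ge\max\{2,\beta/\epsilon\}$, inequality \eqref{eq:LK}
gives
\[
 r\,\|H'\|\le C\,h^{\beta(1-1/N)}\le C\,h^{\beta-\epsilon}.
\]
Hence $|H(t)-G(x)|\le Ch^{\beta-\epsilon}|t|/r$. Together with \eqref{eq:HG},
this proves \eqref{eq:goal}.

\subsubsection*{Step 4. Conclusion}

We have $h^{1/\kappa}/r=h^{\epsilon_0}/c$, which tends to $0$. For small $h$ we
can therefore combine \eqref{eq:goal} with \eqref{eq:chain}, and we find
\[
 |G(x)-G(y)|\le C\,h^{\beta-\epsilon+\epsilon_0\beta_0}=C\,h^{\beta+\epsilon}
 \qquad\text{for }|x-y|\le h .
\]
This holds for all $x$, because $G$ is supported within distance $h$ of $B$.
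It follows that $\|G-G*\varphi_h\|\le Ch^{\beta+\epsilon}$. Finally,
\[
 G-G*\varphi_h=u-u*\tilde\varphi_h,\qquad\text{where}\quad
 \tilde\varphi:=2\varphi-\varphi*\varphi
\]
is a test function with integral one. Lemma~\ref{lem:single}(1), applied to
$\tilde\varphi$, gives the improvement announced in Step~1. \qed

\section{The cohomological equation}\label{sec:dyn}

Let $F$ be a $C^\infty$ diffeomorphism of a closed manifold. It is
\emph{partially hyperbolic} if the tangent bundle has an invariant splitting
$E^s\oplus E^c\oplus E^u$ such that $DF$ contracts $E^s$ and expands $E^u$,
both more strongly than $E^c$. The bundles $E^s$ and $E^u$ are then tangent to
invariant foliations $W^s$ and $W^u$ with $C^\infty$ leaves \cite{HPS77}.
We consider the equation
\begin{equation}\label{eq:coh}
 u\circ F-u=f,\qquad f\in C^\infty .
\end{equation}

\begin{corollary}\label{cor:coh}
Suppose that $E^s$ and $E^u$ are $\theta$-H\"older, that $W^s,W^u$ are
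$\kappa$-accessible, and that $\kappa(1-\theta)<1$. Then every continuous
solution of \eqref{eq:coh} is $C^\infty$.
\end{corollary}

\begin{proof}
We recall the classical argument of \cite{LMM86}. For $y\in W^s(x)$, the
equation and the continuity of $u$ give
\[
 u(y)-u(x)=\sum_{n\ge0}\big(f(F^nx)-f(F^ny)\big).
\]
The derivatives of $F^n$ along stable leaves, of any given positive order, decay
exponentially and uniformly. Hence $u$ is $C^\infty$ along $W^s$. The same
argument for $F^{-1}$ applies to $W^u$, and we conclude by
Theorem~\ref{th:acc}.
\end{proof}

We now show that these assumptions hold on open sets of diffeomorphisms. Let
$A\in SL_2(\Z)$ have eigenvalues $\lambda>1$ and $\lambda^{-1}$. Let
$\tau\in C^\infty(\T^2)$ be a real function such that
\begin{equation}\label{eq:tau}
 \sum_{i\in\Z}\widehat{\tau\circ A^i}(n)\ne0
 \qquad\text{for some }n\in\Z^2\setminus\{0\}.
\end{equation}
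This is the Fourier form of the condition that $\tau$ is not cohomologous to a
constant. An example is $\tau(x)=\cos(2\pi x_1)$. On $\T^3=\T^2\times\T$,
define
\[
 F_0(x,z):=(Ax,\ z+\tau(x)).
\]

\begin{theorem}[Smooth solutions on an open set]\label{th:dyn}
There is a $C^3$-neighborhood $\mathcal U$ of $F_0$ such that, for every
$C^\infty$ diffeomorphism $F\in\mathcal U$, all continuous solutions of
\eqref{eq:coh} are $C^\infty$.
\end{theorem}

\begin{remark}
Arbitrarily close to $F_0$ there are open sets of maps which have a periodic
orbit with non-zero center exponent: it suffices to perturb the rotation on the
fiber $\{0\}\times\T$. These maps are not $r$-bunched for large $r$, so
\cite{Wil13} yields only finitely many derivatives for them. We do not claim
that the conclusion of Theorem~\ref{th:dyn} holds for all accessible partially
hyperbolic diffeomorphisms. That question remains open.
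\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:dyn}]
We check the assumptions of Corollary~\ref{cor:coh} with
$\theta=\frac{99}{100}$ and $\kappa=4$.

\subsubsection*{Step 0. Setup}

We use linear coordinates $(x_u,x_s,z)$ on the universal cover in which
$A=\mathrm{diag}(\lambda,\lambda^{-1})$, with basis $e_u,e_s,e_z$. The rates of
$F_0$ are $\lambda^{-1},1,\lambda$, and $\lambda^{\theta-1}<1$. The stable
manifold theorem and the H\"older section theorem \cite{HPS77,PSW97} thus give
the following facts, for $F$ in a $C^3$-neighborhood of $F_0$.
\begin{itemize}
\item $F$ is partially hyperbolic. The bundles $E^u$ and $E^s$ are spanned by
vector fields $X^u$ and $X^s$ with $\mathrm dx_u(X^u)=\mathrm dx_s(X^s)=1$.
\item These fields are bounded in $C^\theta$ uniformly in $F$. As $F\to F_0$,
they converge uniformly to those of $F_0$, which have the form $(1,0,*)$ and
$(0,1,*)$.
\item The leaves $\gamma^u(\cdot,p)$ and $\gamma^s(\cdot,p)$ through $p$,
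parametrized as integral curves of $X^u$ and $X^s$, are bounded in $C^3$ on
$[-1,1]$, uniformly in $p$ and $F$.
\end{itemize}
We may assume that $|\mathrm dx_s(X^u)|$ and $|\mathrm dx_u(X^s)|$ are at most
$\frac1{10}$. The plane $E^s\oplus E^u$ at $p$ then contains exactly one vector
of the form $(0,1,\sigma(p))$. The function $\sigma$ is $\theta$-H\"older
uniformly in $F$, and it depends continuously on $F$ in the supremum norm.
We measure its roughness along unstable leaves by
\[
 \omega(p,r):=\inf_{\ell\text{ affine}}\ \sup_{|t|\le r}
 |\sigma(\gamma^u(t,p))-\ell(t)| .
\]

\subsubsection*{Step 1. Roughness for $F_0$}

Write $\sigma_0,\omega_0$ for the objects associated with $F_0$. We claim that
\begin{equation}\label{eq:rough0}
 \omega_0(p,r)\ge2r^{3/2}\qquad\text{for all $p$ and all small $r$.}
\end{equation}
The function $\sigma_0$ does not depend on $z$, and the invariance of $E^s$
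reads $\sigma_0\circ A=\lambda(\sigma_0+\partial_s\tau)$. Iterating in both
directions, we get for every $j\ge1$
\begin{equation}\label{eq:sigma0}
 \sigma_0=-\sum_{i\ge0}\partial_s(\tau\circ A^i),\qquad
 \sigma_0=\lambda^j\,\sigma_0\circ A^{-j}
 +\sum_{i=1}^j\partial_s(\tau\circ A^{-i}).
\end{equation}
The series $S:=\sum_{i\ge1}\partial_u^2\partial_s(\tau\circ A^{-i})$ converges
uniformly, since its terms are $O(\lambda^{-i})$.

Suppose that \eqref{eq:rough0} fails at points $x_n\in\T^2$ and scales
$r_n\to0$. Choose integers $j_n$ with $\lambda^{j_n}r_n\to\infty$ and
$\lambda^{j_n}r_n^{3/2}\to0$. Along a subsequence, $A^{j_n}x_n$ converges to
some $y$. On the unstable segment of half-length $\lambda^{j_n}r_n$ centered at
$A^{j_n}x_n$, the function $\lambda^{j_n}\sigma_0\circ A^{-j_n}$ is within
$2\lambda^{j_n}r_n^{3/2}$ of an affine function. The second identity in
\eqref{eq:sigma0} gives, in the limit,
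\[
 \int\sigma_0(y+te_u)\,\psi''(t)\dd t=\int S(y+te_u)\,\psi(t)\dd t
\]
for every test function $\psi$ on $\R$. The line $y+\R e_u$ is dense in $\T^2$,
so this holds for all $y$, and $\partial_u^2\sigma_0=S$ as distributions.
By the first identity in \eqref{eq:sigma0},
\[
 \sum_{i\in\Z}\partial_u^2\partial_s(\tau\circ A^i)=0.
\]
The directions $e_u$ and $e_s$ are irrational, so taking Fourier coefficients
contradicts \eqref{eq:tau}. This proves \eqref{eq:rough0}.

\subsubsection*{Step 2. Roughness for $F$}

We show that there is $r_1>0$ such that, for $F$ close enough to $F_0$,
\begin{equation}\label{eq:rough}
 \omega(p,r)>r^{3/2}\qquad\text{for all $p$ and all }r\le r_1.
\end{equation}
The constants in this step are uniform in $F$.

Write $\gamma=\gamma^u(\cdot,p)$. Then $F(\gamma(t))=\gamma^u(\chi(t),Fp)$,
where $\chi(0)=0$, $|\chi''|\le C$ and $\chi'$ is close to $\lambda$. Moreover
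\[
 \sigma(F(\gamma(t)))=m\big(t,\sigma(\gamma(t))\big),
\]
where $m(t,\cdot)$ is the action on slopes of the map induced by $DF$ on the
quotient by $E^u$. The function $m$ is built from $DF(\gamma(t))$ and from the
tangent vector of the leaf at $F(\gamma(t))$, so it is bounded in $C^2$ on the
relevant range. For $F_0$ it equals $\lambda(\sigma+\partial_s\tau)$, hence
$\partial_\sigma m$ is close to $\lambda$. We may assume that
\[
 \chi'\ge\lambda_1:=\lambda^{9/10},\qquad
 |\partial_\sigma m|\le\lambda^{11/10}.
\]

For $|t|\le r$, a first order expansion of $m$ at $(0,\sigma(p))$ has error
$O(r^{2\theta})$. The best affine approximation of $\sigma\circ\gamma$ on
$[-r,r]$ has slope $O(r^{\theta-1})$. Replacing $t$ by
$\chi(t)/\chi'(0)=t+O(r^2)$ in the affine terms therefore costs
$O(r^{1+\theta})$. We obtain
\[
 \omega(Fp,\lambda_1r)\le\lambda^{11/10}\,\omega(p,r)+Cr^{2\theta}.
\]
Since $\lambda_1^{3/2}>\lambda^{11/10}$ and $2\theta>\frac32$, there is $r_1>0$
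such that, for $r\le r_1$,
\begin{equation}\label{eq:renorm}
 \omega(p,r)\le r^{3/2}\quad\Longrightarrow\quad
 \omega(Fp,\lambda_1r)\le(\lambda_1r)^{3/2}.
\end{equation}
We decrease $r_1$ so that \eqref{eq:rough0} holds for $r\le r_1$. By continuity
in $F$, inequality \eqref{eq:rough} holds for $r\in[r_1/\lambda_1,r_1]$ when
$F$ is close enough to $F_0$. By \eqref{eq:renorm}, it then holds for all
smaller $r$. This determines $\mathcal U$. From now on $F\in\mathcal U$ is
fixed, and constants may depend on it.

\subsubsection*{Step 3. Quadrilaterals do not close}

We claim that, for every $p$ and every small $r$, there is a path with four
legs of length $O(r)$ which starts at $p$ and ends at
\begin{equation}\label{eq:quad}
 p\pm r^4e_z+O(r^{1+4\theta})
\end{equation}
for one of the two signs.

Let $b:=r^2$, $\gamma:=\gamma^u(\cdot,p)$ and $p':=\gamma^s(b,p)$. Let
$\tilde\gamma$ be the unstable leaf through $p'$, parametrized so that
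\[
 D(t):=\tilde\gamma(t)-\gamma(t)=(0,\xi(t),\zeta(t)).
\]
We have $p'=\tilde\gamma(t_*)$ with $|t_*|\le b/10$. At this time
$|\xi-b|\le b/100$ and $|D|\le Cb$. Lemma~\ref{lem:near} shows that, for
$|t|\le r$,
\[
 \xi\ge b/2,\qquad|D^{(i)}|\le C\,b^{1-i(1-\theta)}\quad(i=0,1,2).
\]
Consequently,
\begin{equation}\label{eq:ratio}
 |(\zeta/\xi)''|\le C\,b^{-2(1-\theta)}=C\,r^{-4/100}
 \qquad\text{on }[-r,r].
\end{equation}

Project the stable leaf through $\tilde\gamma(t)$ and the curve $\gamma$ on the
$(x_u,x_s)$-plane. The projections are graphs over $x_s$ and over $x_u$, with
slopes at most $\frac1{10}$. They meet at exactly one point, which depends
continuously on $t$. Thus the stable leaf contains a point
\[
 q(t)=\gamma(t')+T(t)\,e_z,\qquad|t'-t|\le Cb,\quad
 |q(t)-\tilde\gamma(t)|\le Cb,
\]
where $T$ is continuous and $T(t_*)=0$.

Suppose that $|T|\le r^4$ on $[-r,r]$. In the decomposition
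\[
 D(t)=\big(\tilde\gamma(t)-q(t)\big)+T(t)\,e_z+\big(\gamma(t')-\gamma(t)\big),
\]
the first and the last terms are within $Cb^{1+\theta}$ of the lines $E^s$ and
$E^u$ at $\gamma(t)$. So $D(t)$ is within $C(b^{1+\theta}+r^4)$ of the plane
$E^s\oplus E^u$ at $\gamma(t)$, which gives
\[
 |\sigma(\gamma(t))-\zeta(t)/\xi(t)|\le C(b^\theta+r^2).
\]
With \eqref{eq:ratio}, we get $\omega(p,r)\le Cr^{196/100}$. For small $r$ this
contradicts \eqref{eq:rough}.

By continuity, there is $t\in[-r,r]$ with $|T(t)|=r^4$. We travel from $p$ to
$p'$, then to $\tilde\gamma(t)$, then to $q(t)$, and finally along the unstable
leaf for time $-t'$. Comparing the last leg with $\gamma$ by
Lemma~\ref{lem:near}, with $h=r^4$, we obtain \eqref{eq:quad}.

\subsubsection*{Step 4. Accessibility}

Both signs can be achieved in \eqref{eq:quad}. Indeed, let $\Lambda$ be the
homeomorphism which moves every point along the four legs of Step~3, for the
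same four times. Apply Lemma~\ref{lem:near} to each leg of $\Lambda^{-1}$,
starting from the points $p$ and $\Lambda(p)$, which are at distance $O(r^4)$.
This gives
\[
 \Lambda^{-1}(p)-p=p-\Lambda(p)+O(r^{1+4\theta}).
\]

Now let $h=|x-y|$ be small, and write
\[
 y-x=a\,X^u(x)+a'X^s(x)+a''e_z,\qquad|a|+|a'|+|a''|\le Ch.
\]
Following $\gamma^u$ for time $a$ and $\gamma^s$ for time $a'$, we reach a point
$p$ with $y-p=a''e_z+O(h^{1+\theta})$. If $a''\ne0$, we add the four legs of
\eqref{eq:quad}, with $r=|a''|^{1/4}$ and the sign of $a''$. The resulting path
has at most six legs, of length $O(h^{1/4})$. It ends at distance
$O(h^{\theta+1/4})$ from $y$, which is less than $h/2$ for small $h$.

Thus $W^s,W^u$ are $4$-accessible. Since $4(1-\theta)<1$,
Corollary~\ref{cor:coh} applies.
\end{proof}

\end{document}
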